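\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\congest}{\textnormal{\textsf{CONGEST}}\xspace}
\newcommand{\Match}{\textnormal{\textsc{Match}}\xspace}
\newcommand{\Phase}{\textnormal{\textsc{Phase}}\xspace}
\newcommand{\Move}{\textnormal{\textsc{Move}}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}\,}
\newcommand{\mB}{\boldsymbol{B}}
\newcommand{\mL}{\boldsymbol{L}}
\newcommand{\fin}{\mathrm{in}}
\newcommand{\fout}{\mathrm{out}}
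\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\epsilon}

\title{Universal Optimality on Unknown Networks\\ and the Distributed Laplacian Paradigm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The distributed Laplacian solver of Forster, Goranci, Liu, Peng, Sun and Ye, like the fastest algorithms for many other global problems, spends its time simulating communication on minors of the network. On a given network $G$, these problems require $\widetilde\Omega(\SQ(G))$ rounds, where $\SQ(G)$ is the shortcut quality. This bound was known to be attainable when the nodes are told the topology in advance. In the standard \congest model, the best general bounds were $\Ot(\sqrt n+D)$ and $\poly(\SQ(G))\cdot n^{o(1)}$ rounds per simulated step.

We show that communication on any minor can be simulated in
\[ \Ot(\SQ(G))+n^{o(1)} \]
\congest rounds, and also in $\SQ(G)\cdot 2^{O(\sqrt{\log n})}$ rounds, with no knowledge of the topology. It follows that Laplacian systems can be solved in $n^{o(1)}\SQ(G)\log(1/\eps)$ rounds, which is almost optimal on \emph{every} network. Minimum spanning tree, exact minimum cut and approximate shortest paths take $\Ot(\SQ(G))+n^{o(1)}$ rounds. This answers the universal optimality question of Garay, Kutten and Peleg in \congest, up to polylogarithmic factors and an additive subpolynomial term.

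The algorithm does not build an oblivious routing. It plays a cut-matching game on batches of the messages to be delivered, until many messages with the same destination lie in a common virtual expander. The matchings come from a local primal-dual method that finds flows of length $h$ in $\Ot(h)$ rounds. Batching gives the virtual edges a large bandwidth, which turns the usual subpolynomial factor of expander routing into an additive term.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

In the \congest model~\cite{Pel00}, the $n$ nodes of a network $G$ of diameter $D$ exchange $O(\log n)$-bit messages with their neighbors in synchronous rounds. Minimum spanning tree, minimum cut and approximate shortest paths can all be solved in $\Ot(\sqrt n+D)$ rounds, and there are networks on which this is necessary~\cite{DHK12}. Forster, Goranci, Liu, Peng, Sun and Ye~\cite{FGLPSY21} added Laplacian systems to this list, up to a factor $n^{o(1)}$, and used their solver for exact flow problems.

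Such bounds are tight only for the worst network. Garay, Kutten and Peleg~\cite{GKP98} asked for \emph{universally optimal} algorithms, which on each network are about as fast as any algorithm designed for that network.

For all the problems above, this question comes down to one primitive. The algorithms work on minors of $G$, whose vertices are connected sets of nodes, and a step on a minor requires each set to compute a sum or a minimum over its members. This task is called \emph{part-wise aggregation}. In the solver of~\cite{FGLPSY21} a node may belong to as many as $\rho$ sets, and the task is then called \emph{$\rho$-congested}. It is the source of the $\sqrt n+D$ term in that solver.

The difficulty of part-wise aggregation on $G$ is measured by the \emph{shortcut quality} $\SQ(G)$ of Ghaffari and Haeupler~\cite{GH16} (Definition~\ref{def:sq}), which lies between $D$ and $O(\sqrt n+D)$. Haeupler, Wajc and Zuzic~\cite{HWZ21} proved that the three combinatorial problems above need $\widetilde\Omega(\SQ(G))$ rounds on every network $G$. Anagnostides, Lenzen, Haeupler, Zuzic and Gouleakis~\cite{ALHZG22} proved the same for Laplacian systems. Both papers give nearly matching algorithms when all nodes know the topology in advance, and leave the standard model open. There, the best general result we know is due to Haeupler, R\"acke and Ghaffari~\cite{HRG22}, and takes $\poly(\SQ(G))\cdot n^{o(1)}$ rounds. This is almost optimal when $\SQ(G)=n^{o(1)}$, but it loses a polynomial factor once $\SQ(G)$ is a power of $n$.

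We remove the need to know the topology. To state the bounds, write
\[
\T(Q)=\min\Bigl\{\;\Ot(Q)+n^{O(1/\log\log n)},\;\; Q\cdot 2^{O(\sqrt{\log n})}\;\Bigr\}.
\]

\begin{theorem}
\label{thm:main}
There is a randomized \congest algorithm that, on every network $G$, solves $\rho$-congested part-wise aggregation in $\T(\rho\cdot\SQ(G))$ rounds with high probability. The nodes need to know neither the topology nor $\SQ(G)$.
\end{theorem}

The algorithm also competes with the best solution of the particular instance, which can be much better than $\SQ(G)$.

\begin{theorem}
\label{thm:instance}
The following hold in \congest with high probability, without knowledge of $Q$.
\begin{enumerate}
\item If a family of disjoint connected parts has a shortcut of quality $Q$, then part-wise aggregation can be solved, and a shortcut of quality $\T(Q+D)$ can be constructed, in $\T(Q+D)$ rounds.
\item If the pairs of a multiple-unicast instance can be joined by paths of length at most $Q$ that use each edge at most $Q$ times, then all messages can be delivered in $\T(Q+D)$ rounds.
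\end{enumerate}
\end{theorem}

\subsection{Applications to Laplacian Systems and Global Problems}

Known reductions turn Theorem~\ref{thm:main} into the following two results. Weights are positive integers bounded by $\poly(n)$, and $\mL$ is the Laplacian of the weighted network.

\begin{theorem}
\label{thm:laplacian}
On every network $G$, given $b\perp\mathbf 1$ and $\eps\le 1/2$, a vector $x$ with $\|x-\mL^\dagger b\|_{\mL}\le\eps\|b\|_{\mL^\dagger}$ can be computed with high probability in $n^{o(1)}\,\SQ(G)\log(1/\eps)$ \congest rounds.
\end{theorem}

\begin{theorem}
\label{thm:global}
On every network $G$, a minimum spanning tree and an exact minimum cut can be computed with high probability in $\T(\SQ(G))$ \congest rounds. Undirected single-source shortest paths can be approximated within $1+\eps$ in $\poly(1/\eps)\cdot\T(\SQ(G))$ rounds.
\end{theorem}

By the lower bounds of~\cite{HWZ21,ALHZG22}, Theorem~\ref{thm:laplacian} is optimal up to $n^{o(1)}$ on every network, for $\eps\ge 1/\poly(n)$. For constant $\eps$, Theorem~\ref{thm:global} is optimal up to \emph{polylogarithmic} factors on every network with $\SQ(G)\ge n^{1/\log\log n}$, and up to $2^{O(\sqrt{\log n})}$ on all others.

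Two losses remain. We do not remove the additive term in $\T$. Doing so would give a polylogarithmic-round minimum spanning tree algorithm on expanders,  where the best bound we know is $2^{O(\sqrt{\log n})}$~\cite{GL18}. Also, the factor $n^{o(1)}$ in Theorem~\ref{thm:laplacian} is inherited from the recursion of~\cite{FGLPSY21}.

\subsection{Related Work}

\paragraph{Shortcuts and Routing}
Near-optimal shortcuts can be constructed for special classes such as minor-free networks~\cite{GH16,GH21}. The general results are based on hop-constrained oblivious routing, which is computed offline in~\cite{GHZ21,HWZ21} and through a hierarchy of hop-constrained expander decompositions in~\cite{HRG22}. Low-step flow emulators~\cite{HHLRS24} avoid the polynomial dependence on the hop bound in the sequential and parallel settings. We use none of these structures. Section~\ref{sec:wide} adapts the hierarchical expander routing of Ghaffari, Kuhn and Su~\cite{GKS17} and Ghaffari and Li~\cite{GL18} to edges of large bandwidth.

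\paragraph{Cut-Matching Games}
The game is due to Khandekar, Rao and Vazirani~\cite{KRV09}. Our entropy potential is that of Khandekar, Khot, Orecchia and Vishnoi~\cite{KKOV07}. Cut players that look for sparse cuts or decompositions of the current virtual graph appear in~\cite{KKOV07,CGLNPS20,HHG25}. Our game has a different stopping rule: it ends when the virtual graph serves one unknown demand, and that demand guarantees that the matching player can always respond.

\paragraph{Short Flows}
Haeupler, Hershkowitz and Saranurak~\cite{HHS23} compute $(1-\eps)$-approximate $h$-length flows in $\poly(h,1/\eps,\log n)$ rounds. We can tolerate slack in length and congestion, but need a linear dependence on $h$. We use Sherman's area-convex regularizer~\cite{She17}, as developed in~\cite{JST19,AJJST22}. A direct \congest implementation of that method for bipartite matching costs a factor $D$ per iteration~\cite{BJMY25}. Our variant needs no global communication.

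\section{Preliminaries}
\label{sec:prelim}

\paragraph{General notation.}
The network $G=(V,E)$ is connected and simple, and $n$ is larger than a suitable constant. A \emph{word} has $O(\log n)$ bits, and $\Ot$ hides factors $\polylog n$. ``With high probability'' means with probability $1-n^{-c}$ for any desired constant $c$. When a subroutine is correct and within its time budget with high probability, we analyze an idealized version that always is. The two executions agree with high probability, since we make only polynomially many calls.

The set $\vec E$ contains both orientations of each edge. A \emph{flow} is a vector $x\in\R_{\ge0}^{\vec E}$, and $\fin_v(x)$ and $\fout_v(x)$ are its totals on the arcs entering and leaving $v$. It \emph{routes} the ordered pairs $(s_j,t_j)$ if $\fout_v(x)-\fin_v(x)=|\{j:s_j=v\}|-|\{j:t_j=v\}|$ for all $v$. This is a single-commodity condition: the flow need not take $s_j$ to $t_j$.

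\paragraph{Aggregation and shortcuts.}
An \emph{instance} consists of $\poly(n)$ \emph{groups} $P_i\subseteq V$ with distinct one-word \emph{keys}. For each $v\in P_i$ there is a \emph{token} $(v,i)$ located at $v$. Node $v$ knows the key and a one-word value for each of its tokens. Each token must learn the aggregate of the values in its group, under a commutative and associative operation on words. We adjoin a neutral element to the operation. There are two kinds of instances.
\begin{itemize}
\item In \emph{$\rho$-congested part-wise aggregation}, each $G[P_i]$ is connected and each node is in at most $\rho$ groups, which are called parts.
\item In \emph{multiple unicast}, each group consists of two nodes.
\end{itemize}

\begin{definition}[\cite{GH16}]
\label{def:sq}
A \emph{shortcut} for disjoint connected parts $P_i$ assigns a subgraph $S_i\subseteq G$ to each part. It has \emph{congestion} $c$ and \emph{dilation} $d$ if each edge lies in at most $c$ of the $S_i$ and each $G[P_i]\cup S_i$ has diameter at most $d$. Its \emph{quality} is $c+d$. The number $\SQ(G)$ is the maximum, over all families of disjoint connected parts, of the least quality of a shortcut.
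\end{definition}

The single part $V$ shows that $\SQ(G)\ge D$.

\paragraph{Expander decomposition.}
A graph has \emph{conductance} at least $\phi$ if each vertex set $S$ has at least $\phi\min\{\mathrm{vol}(S),\mathrm{vol}(\overline S)\}$ edges leaving it, where $\mathrm{vol}$ is the sum of degrees. Apart from textbook tools, the proofs of Theorems~\ref{thm:main} and~\ref{thm:instance} use only the following result. As usual, the nodes are given an upper bound on the number of vertices.

\begin{lemma}[Chang and Saranurak~\cite{CS20}]
\label{lem:ed}
Let $H$ be a network with at most $\poly(n)$ vertices and let $0<\eps<1$. In $\poly(\eps^{-1},\log n)$ \congest rounds on $H$, one can with high probability delete at most $\eps|E(H)|$ edges so that each remaining component has conductance at least $\phi=1/\poly(\eps^{-1},\log n)$.
\end{lemma}

We call these components, including isolated vertices, \emph{clusters}.

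\paragraph{\congest model.}
Nodes have distinct one-word identifiers and know $n$. Local computation is free. At the start we build a BFS tree of $G$ in $O(D)$ rounds and use it for global counts.

\section{Overview}
\label{sec:overview}

Suppose for now that the tokens come in pairs, and that the pairs can be joined by unknown paths of length and congestion $Q\ge D$. It is enough to bring a constant fraction of the pairs together, since we can then repeat with the rest.

\paragraph{A Game against the Hidden Paths}
We grow a virtual graph $H$, whose edges are paths in $G$, and compute its expander decomposition. If many pairs lie within clusters, expander routing brings them together. Otherwise, color each cluster red or blue at random. Many pairs now have one token of each color, so the hidden paths form a large, short flow from red to blue. A \emph{single-commodity} flow computation therefore finds a large red--blue matching, which we add to $H$.

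The matching need not join any token to its partner. It does, however, join different clusters, and an entropy argument shows that this can happen only $O(\log n)$ times.

\paragraph{Short Flows in Linear Time}
The flow computation has to take $\Ot(Q)$ rounds, so each iteration can afford only communication between neighbors. The flow may also be tiny compared with the size of the network, so the error must be relative to the flow itself. We use an implicit primal-dual iteration with Sherman's regularizer, in which the entropy is not normalized. Each implicit step is a contraction in the maximum norm and is solved by $O(\log n)$ local updates. Independent random walks then round the flow to paths.

\paragraph{Wide Edges}
So far the overhead is polylogarithmic except for expander routing, which costs a factor $2^{O(\sqrt{\log n})}$. We avoid this factor by collecting the tokens in batches of $Q$, called \emph{hubs}, and playing the game on hubs. The paths between hubs are then almost edge-disjoint. By pipelining, a virtual edge carries $Q$ words in about the time needed for one word. With this bandwidth, a routing hierarchy can branch $\sqrt Q$ ways at constant cost per level. Its overhead is $2^{O(\log n/\log Q)}$, which is polylogarithmic once $Q\ge n^{1/\log\log n}$.

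\section{Full Algorithm and Analysis}
\label{sec:full}

We first isolate the property of an instance that the algorithm uses. We then state two building blocks, proved in Sections~\ref{sec:flow} and~\ref{sec:wide}, and derive Theorems~\ref{thm:main} and~\ref{thm:instance} from them.

\subsection{Linked Instances}

A \emph{pairing} of a token set $A$ is a family of disjoint pairs from $A$, each inside one group, that leaves at most one token of each group in $A$ unpaired.

\begin{definition}
\label{def:linked}
An instance is \emph{$Q$-linked} if every token set $A$ has a pairing with the following property. For any $N$ of its pairs, oriented arbitrarily, some flow $x$ routes them with $\|x\|_\infty\le Q$ and $\|x\|_1\le QN$.
\end{definition}

The pairing and the flows appear only in the analysis. Every instance is $\poly(n)$-linked.

\begin{lemma}
\label{lem:linked}
\leavevmode
\begin{enumerate}
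\item A multiple-unicast instance whose pairs can be joined by paths of length and congestion at most $Q$ is $Q$-linked.
\item Disjoint parts that have a shortcut of quality $Q\ge1$ form a $2Q$-linked instance.
\item Every $\rho$-congested part-wise aggregation instance is $4\rho\,\SQ(G)$-linked.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is immediate. For the other parts, consider a rooted tree containing the tokens of one group that belong to $A$. Process it from the leaves upward. Each vertex $z$ takes its own token, if any, and the tokens passed up by its children. It pairs them arbitrarily and passes the leftover token, if any, to its parent. Each edge carries at most one token, so the pairs are joined by edge-disjoint paths.

For part 2, let the shortcut have congestion $c$ and dilation $d$, and use a BFS tree of $G[P_i]\cup S_i$ for part $i$. The paths have length at most $2d$, and each edge is used at most $c+1$ times.

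For part 3, use a spanning tree of each $G[P_i]$. A token that travels from $v$ to $z\ne v$ follows a \emph{leg} from $v$ to a child of $z$, and then one \emph{top edge}. Each vertex of a leg passed that token upward, so the legs of one tree are vertex-disjoint. Fix $N$ oriented pairs, orient their legs and top edges accordingly, and discard legs without edges. There are at most $2N$ top edges, with congestion at most $\rho$. There are at most $2N$ legs, and each vertex $v$ lies on $k_v\le\rho$ of them. Let $t_v$ be the number of legs that end at $v$.

Form a bipartite multigraph with vertices $v^+$ and $v^-$ for $v\in V$. It has an edge $u^+v^-$ for each occurrence of an arc $(u,v)$ on a leg, and $\rho-k_v$ dummy edges $v^+v^-$. All degrees are at most $\rho$, and $v^+$ has degree $\rho-t_v$. By K\H{o}nig's theorem there is a proper edge coloring with $\rho$ colors. The arcs of one color form vertex-disjoint directed paths and cycles. If a path of some color ends at $v$, then neither an outgoing arc nor a dummy edge at $v$ has this color, so the color is missing at $v^+$. Hence there are at most $\sum_v t_v\le 2N$ paths over all colors.

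Discard the cycles. The paths of one color are disjoint connected parts. A shortcut for them replaces each path by one with the same endpoints and length at most $\SQ(G)$, with congestion at most $\SQ(G)+1$. None of these changes affects the net flow at any vertex. Adding the top edges, we obtain a flow $x$ that routes the pairs, with $\|x\|_\infty\le\rho(\SQ(G)+2)$ and $\|x\|_1\le 2N(\SQ(G)+1)$.
\end{proof}

\subsection{Building Blocks}

Hubs are virtual vertices, each hosted by a node of $G$. There are at most $\poly(n)$ of them. Suppose node $v$ hosts $r_v$ red and $b_v$ blue hubs. A flow $x$ is a \emph{red--blue flow of value $\nu$} if $\fout_v(x)-\fin_v(x)=r'_v-b'_v$ for some real numbers $0\le r'_v\le r_v$ and $0\le b'_v\le b_v$ with $\sum_v r'_v=\nu$.

\begin{lemma}
\label{lem:match}
For an integer $1\le h\le\poly(n)$, there is a routine $\Match(h)$ that in $O(h\log^2n)$ rounds computes a matching $M$ between red and blue hubs, and joins each matched pair by a path of at most $3h$ edges. Each node on a path knows its neighbors on that path.
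\begin{enumerate}
\item With high probability, each edge lies on $O(\log n)$ paths.
\item If there is a red--blue flow $x^*$ of value $\nu\ge1/h$ with $\|x^*\|_\infty\le1$ and $\|x^*\|_1\le h\nu$, then $\E|M|\ge\nu/8$.
\end{enumerate}
\end{lemma}

In a \emph{wide round} of a virtual graph, each edge carries $Q$ words in each direction.

\begin{lemma}
\label{lem:wide}
Let $2^{\sqrt{\log n}}\le Q\le\poly(n)$. Let $X$ be a connected graph with at most $\poly(n)$ vertices, maximum degree at most $R$ and conductance at least $\phi$, where $R,1/\phi\le\polylog n$. Suppose each vertex holds at most $Q$ tokens. In $2^{O(\log n/\log Q)}\polylog n$ wide rounds, with high probability each token learns the aggregate of the values of all tokens in $X$ with its key.
\end{lemma}

\subsection{One Phase}

Call a token set $A$ \emph{proper} if it is nonempty and no group has exactly one token in $A$. Let $Q\le\poly(n)$ be an integer that is at least $2^{\sqrt{\log n}}$ and at least the depth of the BFS tree. Put $\gamma=1/576$, and let $R=\lceil C\log n\rceil$ for a large constant $C$.

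\begin{algorithm}[ht]
\caption{$\Phase(A,Q)$}
Number the tokens of $A$ from $0$, in depth-first order along the BFS tree\;
Form $k=\lceil|A|/Q\rceil$ hubs. Hub $i$ has the tokens numbered $iQ,\dots,(i+1)Q-1$ and is hosted by the node of token $iQ$. Send a copy of each token to its hub\;
Let $H_0$ be the edgeless graph on the hubs\;
\For{$j=1,\dots,R$}{
Decompose $H_{j-1}$ into clusters by Lemma~\ref{lem:ed}, with $\eps=\gamma/(4R^2)$\;
Put two tokens in the same \emph{class} if they have the same key and their hubs lie in the same cluster. Count the classes\;
\lIf{there are at most $5|A|/6$ classes}{\Return the classes}
Color each cluster red or blue, uniformly and independently\;
$M_j\gets\Match(5Q)$, and $H_j\gets H_{j-1}\cup M_j$ with parallel edges merged\;
}
\Return ``fail''\;
\end{algorithm}

\begin{lemma}
\label{lem:cost}
$\Phase(A,Q)$ takes $\Ot(Q)\cdot2^{O(\log n/\log Q)}$ rounds with high probability. If it returns classes, any later aggregation within the classes can be performed in the same number of rounds.
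\end{lemma}

\begin{proof}
The numbering is computed from subtree counts in $O(D)$ rounds, and these counts also tell each token how to reach its hub along the tree. The tokens below a tree edge have consecutive numbers, so at most two hubs have tokens on both sides of the edge. Therefore
\begin{equation}
\label{eq:tree}
\text{the token-to-hub paths have length at most $2Q$ and congestion at most $2Q$.}
\end{equation}
Random delays~\cite{LMR94} send one word along each of these paths, in either direction, in $O(Q\log n)$ rounds.

Each $H_j$ has maximum degree at most $R$. Its edges are paths of length at most $15Q$ in $G$, with congestion $O(R\log n)$. Share each edge of $G$ evenly among its paths and pipeline $Q$ words along each path. This simulates a wide round of $H_j$ in $O(QR\log n)$ rounds.

The decomposition takes $\polylog n$ wide rounds. So does spreading a random color through each cluster, since clusters have polylogarithmic diameter. Lemma~\ref{lem:wide}, applied in all clusters at once, aggregates within classes. In particular each token can learn whether it has the least identifier in its class, and we count these tokens over the BFS tree. Each call to \Match takes $O(Q\log^2n)$ rounds.
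\end{proof}

The next two lemmas bound the matchings from below and from above.

\begin{lemma}
\label{lem:lower}
Suppose the instance is $Q$-linked and $A$ is proper. Condition on the execution up to the coloring step of iteration $j$, and suppose the phase has not returned. Then $\E|M_j|\ge\gamma k$.
\end{lemma}

\begin{proof}
If $k=1$ there are at most $|A|/2$ classes, and the phase returns at once. So $k\ge2$, which gives $k\le 2|A|/Q$.

Fix a pairing of $A$ as in Definition~\ref{def:linked}. It has at least $|A|/3$ pairs, because $\lfloor s/2\rfloor\ge s/3$ for $s\ge2$. A class of size $s$ contains at most $s-1$ pairs. Since there are more than $5|A|/6$ classes, fewer than $|A|/6$ pairs lie inside classes. Thus at least $|A|/6$ pairs have their tokens in different clusters. If $N$ is the number of pairs that receive two different colors, then $\E N\ge|A|/12$.

Fix a coloring with $N\ge1$ and orient these pairs from red to blue. Take the flow from Definition~\ref{def:linked}. Add the tree path from each red token's hub to the token, and from each blue token to its hub. By~\eqref{eq:tree}, the resulting flow $x$ satisfies $\|x\|_\infty\le3Q$ and $\|x\|_1\le5QN$. Each hub sends or receives at most $Q$ units. Hence $x^*=x/(3Q)$ is a red--blue flow of value $\nu=N/(3Q)\ge1/(5Q)$, with $\|x^*\|_\infty\le1$ and $\|x^*\|_1\le5Q\nu$. By Lemma~\ref{lem:match},
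\[
\E|M_j|\ge\frac{\E N}{24Q}\ge\frac{|A|}{288Q}\ge\gamma k. \qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:upper}
If the phase fails, then $\sum_{j=1}^R|M_j|\le k\ln k+\gamma kR/4$.
\end{lemma}

\begin{proof}
Give each hub $u$ a probability distribution $p_u$ on hubs, initially the point mass at $u$. When $M_j$ is added, replace $p_u$ and $p_v$ by their average for every $uv\in M_j$. Let $\Phi_j=\sum_u\mathrm{Ent}(p_u)$ after $j$ matchings, where $\mathrm{Ent}$ is the entropy in nats. Then $\Phi_0=0$ and $\Phi_R\le k\ln k$.

Fix $j$, and let $X_u$ be the cluster of $u$ in the decomposition of $H_{j-1}$. Put $\lambda_u=1-p_u(X_u)$. Follow $\sum_u\lambda_u$ through the matchings $M_1,\dots,M_{j-1}$, keeping these clusters fixed. It starts at $0$. Averaging two hubs of one cluster does not change it, and averaging hubs of different clusters raises it by at most $1$. The graph $H_{j-1}$ has at most $Rk/2$ edges, of which at most $\eps Rk/2$ join different clusters, and each occurs in at most $R$ matchings. So just before $M_j$ is added,
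\[
\sum_u\lambda_u\le\eps R^2k/2=\gamma k/8 .
\]

Let $uv\in M_j$ and $q=(p_u+p_v)/2$. The hubs $u$ and $v$ have different colors, so $X_u\cap X_v=\emptyset$. The total variation distance of $p_u$ and $p_v$ is therefore $\theta\ge p_u(X_u)-p_v(X_u)\ge1-\lambda_u-\lambda_v$. Both distributions are at distance $\theta/2$ from $q$. By Pinsker's inequality,
\[
2\,\mathrm{Ent}(q)-\mathrm{Ent}(p_u)-\mathrm{Ent}(p_v)
=\mathrm{KL}(p_u\|q)+\mathrm{KL}(p_v\|q)\ge\theta^2\ge2\theta-1\ge1-2\lambda_u-2\lambda_v .
\]
Summing over $M_j$ gives $\Phi_j-\Phi_{j-1}\ge|M_j|-\gamma k/4$. Now sum over $j$.
\end{proof}

\begin{lemma}
\label{lem:phase}
If the instance is $Q$-linked and $A$ is proper, then with high probability $\Phase(A,Q)$ does not fail.
\end{lemma}

\begin{proof}
Let $Z_j=|M_j|/k$ if $M_j$ is computed, and $Z_j=1$ otherwise. Then $Z_j\in[0,1]$, and its expectation given the past is at least $\gamma$ by Lemma~\ref{lem:lower}. By the Azuma--Hoeffding inequality, $\sum_jZ_j>\gamma R/2$ except with probability $e^{-\gamma^2R/2}$. If the phase fails, Lemma~\ref{lem:upper} gives $\sum_jZ_j\le\ln k+\gamma R/4\le\gamma R/2$, provided $C$ is large enough.
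\end{proof}

\subsection{Merging Fragments and a Proof of Theorems~\ref{thm:main} and~\ref{thm:instance}}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:instance}]
Let the instance be $Q^*$-linked, with $Q^*$ given by Lemma~\ref{lem:linked}.

\emph{The algorithm.} We maintain a partition of each group into \emph{fragments}, initially single tokens. The \emph{leader} of a fragment is its token of least identifier. A leader is \emph{active} if its fragment is not the whole group. The set $A$ of active leaders is therefore proper or empty.

Start with $Q$ equal to the larger of $\lceil2^{\sqrt{\log n}}\rceil$ and the depth of the BFS tree. While $A\ne\emptyset$, run $\Phase(A,Q)$. If it fails, double $Q$. Otherwise, merge fragments whose leaders lie in the same class, and update $A$.

\emph{Aggregating within fragments.} Replay the class aggregations of the successful phases in order. After each of them, every new leader knows the aggregate of its new fragment. Then replay them in reverse order, with each class leader supplying its final result and the other members supplying the neutral element. Now every token knows the aggregate of its current fragment. When $A=\emptyset$, this solves the instance.

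\emph{Updating $A$.} For multiple unicast, count the tokens in each fragment. For connected parts, tell each token its leader, and let neighboring nodes exchange their lists of keys and leaders in $O(\rho)$ rounds. Since each part is connected, a fragment is incomplete exactly when one of its tokens sees a different leader for its key at a neighbor. One more aggregation tells this to the leader. The initial set $A$ is found in the same way.

\emph{Round complexity.} Each successful phase shrinks $A$ by a factor of $5/6$, so there are $O(\log n)$ of them. By Lemma~\ref{lem:phase}, with high probability no phase with $Q\ge Q^*$ fails. Hence there are $O(\log n)$ failed phases, and $Q=O(Q^*+D+2^{\sqrt{\log n}})$ throughout. In total we run $O(\log n)$ phases, $O(\log n)$ list exchanges and $O(\log^2n)$ class aggregations.

By Lemma~\ref{lem:cost}, a phase or class aggregation with parameter $Q$ costs $\Ot(Q)\cdot2^{c\log n/\log Q}$ rounds, for a constant $c$. The last factor is always at most $2^{c\sqrt{\log n}}$. If $Q\ge n^{1/\log\log n}$ it is at most $\log^cn$. If $Q<n^{1/\log\log n}$, the whole cost is $n^{O(1/\log\log n)}$. The total is thus $\T(Q^*+D)$, plus $O(\rho\log n)$ for connected parts. As $\SQ(G)\ge D$, this gives all the claimed round bounds.

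\emph{The shortcut.} Let the last forward replay take $t$ rounds. Values travel in records labeled by their keys, and records are only forwarded, copied, or combined with records of the same key (see Section~\ref{sec:wide}). Let $S_i$ consist of the edges crossed by a record with the key of $P_i$. Each edge carries $O(t)$ records, so the congestion is $O(t)$. Every record can be traced back to a node of $P_i$ along at most $t$ edges of $S_i$. The value of every node of $P_i$ reaches the leader along at most $t$ such edges. So the dilation is at most $4t$.
\end{proof}

\section{Short Flows with Local Communication}
\label{sec:flow}

In this section we prove Lemma~\ref{lem:match}. Let $r(V)=\sum_vr_v$, and define the \emph{excess} of a flow $x$ at $v$ as
\[
\ex_v(x)=\bigl(r_v+\fin_v(x)-\fout_v(x)-b_v\bigr)^+ .
\]
We first compute a short flow of small excess, and then round it.

\begin{lemma}
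\label{lem:frac}
There is a deterministic $O(h\log^2n)$-round algorithm that computes a flow $f\in[0,1]^{\vec E}$, with each entry known to both endpoints. If a flow $x^*$ as in Lemma~\ref{lem:match} exists, then
\begin{equation}
\label{eq:frac}
\frac{\|f\|_1}{3h}+\sum_v\ex_v(f)\le r(V)-\frac\nu4 .
\end{equation}
\end{lemma}

\subsection{An Implicit Primal-Dual Iteration}

Let $\mB$ be the matrix with rows indexed by $I=V\cup\vec E$ and columns indexed by $\vec E$. The column of $a=(u,v)$ has $-1$ in row $u$, has $+1$ in rows $v$ and $a$, and is zero elsewhere. Let $\beta_v=b_v-r_v$ and $\beta_a=1$. Then
\[
P(x):=\sum_{i\in I}(\mB x-\beta)_i^+=\sum_v\ex_v(x)+\sum_a(x_a-1)^+=\max_{y\in[0,1]^I}\langle y,\mB x-\beta\rangle .
\]
Absolute values, squares, quotients, logarithms and exponentials are applied entrywise. Set
\[
\xi=n^{-2},\qquad c=\frac2{5h},\qquad\delta=\frac1{225h},\qquad J=\lceil4h(30+54\ln n)\rceil .
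\]

For $t=1,\dots,J$ we compute vectors $\hat y_t\in[0,1]^I$ and $x_t\in\R_{>0}^{\vec E}$. Given the earlier ones, define two maps
\begin{align*}
X_t(y)&=\xi\exp\Bigl(-\frac1{27}\Bigl[tc\mathbf 1+\mB^\top\Bigl(y+\sum_{s<t}\hat y_s\Bigr)+|\mB|^\top y^2\Bigr]\Bigr),\\
Y_t(x)&=\mathrm{clip}\Bigl(\frac{(\mB x-\beta)+\sum_{s<t}(\mB x_s-\beta)}{2\,|\mB|x}\Bigr),
\end{align*}
where $\mathrm{clip}$ projects each entry onto $[0,1]$. The denominators are positive for $x>0$.

\begin{lemma}
\label{lem:step}
In $O(\log n)$ rounds we can compute $\hat y_t\in[0,1]^I$ such that $x_t=X_t(\hat y_t)$ and $y_t=Y_t(x_t)$ satisfy $\|\hat y_t-y_t\|_\infty\le\delta$.
\end{lemma}

\begin{proof}
We show that $Y_t\circ X_t$ is $\frac12$-Lipschitz on $[0,1]^I$ in the maximum norm. Each column of $\mB$ has three entries $\pm1$, so $\ln X_t$ is Lipschitz with constant $(3+6)/27=1/3$.

Now let $\ln x$ move along a line at speed at most $1$ in each coordinate. Write an entry of $Y_t(x)$ as $\mathrm{clip}(q)$, with $q=U/(2W)$ and $W=(|\mB|x)_i$. Then $|U'|\le W$ and $|W'|\le W$. Whenever $q\in[0,1]$,
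\[
|q'|=\Bigl|\frac{U'}{2W}-q\,\frac{W'}W\Bigr|\le\frac32 .
\]
So $Y_t$ is $\frac32$-Lipschitz as a function of $\ln x$, which proves the claim.

Start from $y=0$ and repeat $y\gets Y_t(X_t(y))$ for $\lceil\log_2(3/\delta)\rceil$ steps. After each step, round to $O(\log n)$-bit numbers in $[0,1]$ with error at most $\delta/6$. The result $\hat y_t$ is within $\delta/3+2\cdot\delta/6=2\delta/3$ of the fixed point. Hence $\|\hat y_t-y_t\|_\infty\le\frac32\cdot\frac{2\delta}3=\delta$.

Each step takes one round, in which every node $v$ sends its rounded entry $y_v$ to its neighbors. For an arc $a=(u,v)$, the entries $x_a$ and $y_a$ are determined by the numbers sent so far by $u$ and $v$, so both endpoints can compute them. Node $v$ computes its next entry from the values $x_a$ on its incident arcs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frac}]
Run the $J$ steps and put $\bar x=\frac1J\sum_tx_t$ and $f=\min\{\bar x,1\}$. This takes $O(h\log^2n)$ rounds.

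We first absorb the rounding errors into the costs. Let $e_0=0$ and
\[
e_t=|\mB|^\top(\hat y_t^2-y_t^2),\qquad c_t=c\mathbf 1+\mB^\top(\hat y_t-y_t)+e_t-e_{t-1}.
\]
Then $\|c_t-c\mathbf 1\|_\infty\le3\delta+6\delta+6\delta=\frac1{15h}$, so all entries of $c_t$ lie in $[\frac1{3h},\frac1{2h}]$. The definitions of $x_t$ and $y_t$ now read exactly
\begin{equation}
\label{eq:kkt}
27\ln\frac{x_t}\xi+|\mB|^\top y_t^2+\sum_{s\le t}(c_s+\mB^\top y_s)=0,
\qquad
y_t=\mathrm{clip}\Bigl(\frac{\sum_{s\le t}(\mB x_s-\beta)}{2\,|\mB|x_t}\Bigr).
\end{equation}

On the domain $\R_{\ge0}^{\vec E}\times[0,1]^I$ define
\begin{align*}
\Psi(x,y)&=\langle|\mB|x,y^2\rangle+27\sum_a\Bigl(x_a\ln\frac{x_a}\xi-x_a+\xi\Bigr),\\
\ell_s(x,y)&=\langle c_s+\mB^\top y_s,x\rangle-\langle\mB x_s-\beta,y\rangle .
\end{align*}
The function $\Psi$ is nonnegative. It is also convex. Indeed, the scalar function $xy^2+2x\ln x$ has Hessian $\bigl(\begin{smallmatrix}2/x&2y\\2y&2x\end{smallmatrix}\bigr)$, which is positive semidefinite for $|y|\le1$. Each arc contributes three terms $x_ay_i^2$, and $27\ge3\cdot2$.

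The equations~\eqref{eq:kkt} are the first-order optimality conditions for $F_t=\Psi+\sum_{s\le t}\ell_s$. Hence $(x_t,y_t)$ minimizes $F_t$. As in the ``be the leader'' argument~\cite{KV05},
\[
\min F_t=F_{t-1}(x_t,y_t)+\ell_t(x_t,y_t)\ge\min F_{t-1}+\ell_t(x_t,y_t),
\]
and $\min F_0\ge0$. Therefore $\sum_t\ell_t(x_t,y_t)\le F_J(x^*,y)$ for every $y\in[0,1]^I$. Since $\ell_t(x_t,y_t)=\langle c_t,x_t\rangle+\langle\beta,y_t\rangle$, this rearranges to
\[
\sum_t\bigl[\langle c_t,x_t\rangle+\langle y,\mB x_t-\beta\rangle\bigr]
\le\sum_t\bigl[\langle c_t,x^*\rangle+\langle y_t,\mB x^*-\beta\rangle\bigr]+\Psi(x^*,y).
\]
Divide by $J$ and maximize over $y$ to get
\begin{equation}
\label{eq:gap}
\frac{\|\bar x\|_1}{3h}+P(\bar x)\le\frac{\|x^*\|_1}{2h}+P(x^*)+\frac1J\max_y\Psi(x^*,y).
\end{equation}

We bound the three terms on the right. The first is at most $\nu/2$. For the second, $x^*\le1$ and $\ex_v(x^*)\le r_v-r'_v$, so $P(x^*)\le r(V)-\nu$. For the third, $x^*\le1$ and $|\vec E|\,\xi\le1\le h\nu$ give
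\[
\Psi(x^*,y)\le3\|x^*\|_1+27\bigl(2\|x^*\|_1\ln n+1\bigr)\le(30+54\ln n)h\nu\le J\nu/4 .
\]
So the right side of~\eqref{eq:gap} is at most $r(V)-\nu/4$.

Finally, lowering the flow on an arc by some amount raises the total excess by at most that amount. Thus $\sum_v\ex_v(f)\le P(\bar x)$. Also $\|f\|_1\le\|\bar x\|_1$, and~\eqref{eq:frac} follows.
\end{proof}

\subsection{Rounding by Random Walks}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Compute $f$ by Lemma~\ref{lem:frac} and put
\[
m_v=\fout_v(f)+b_v+\ex_v(f)\ \ge\ r_v+\fin_v(f).
\]
Start an independent walker at each red hub. A walker at node $v$ leaves along an outgoing arc $a$ with probability $f_a/m_v$. It stops at each blue hub hosted by $v$ with probability $1/m_v$, and it dies with probability $\ex_v(f)/m_v$. A walker that completes $3h$ moves is discarded.

The expected total number of visits to $v$ is at most $m_v$. Indeed, suppose this holds for visits made within $j$ moves. Then each arc $a$ is crossed at most $f_a$ times in expectation within $j+1$ moves. So $v$ is visited at most $r_v+\fin_v(f)\le m_v$ times in expectation within $j+1$ moves. Consequently, in expectation:
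\begin{itemize}
\item arc $a$ is crossed at most $f_a\le1$ times;
\item at most $\sum_v\ex_v(f)$ walkers die, and at most $\|f\|_1/(3h)$ are discarded;
\item each blue hub $u$ receives $\mu_u\le1$ walkers.
\end{itemize}

The number of distinct walkers that use an arc is a sum of independent indicators with mean at most $1$. It is $O(\log n)$ for all arcs with high probability, so the walks finish in $O(h\log n)$ rounds. Each blue hub that receives a walker accepts one. It notifies the red hub by following, at each node, the arc on which that walker first arrived. This traces a simple path of at most $3h$ edges, all crossed by the walker, and proves part~1.

Under the assumption of part 2, inequality~\eqref{eq:frac} gives $\sum_u\mu_u\ge\nu/4$. By independence, hub $u$ is matched with probability at least $1-e^{-\mu_u}\ge\mu_u/2$. Hence $\E|M|\ge\nu/8$.
\end{proof}

\section{Aggregation in Expanders with Wide Edges}
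\label{sec:wide}

In this section we prove Lemma~\ref{lem:wide}. All rounds are wide rounds of $X$.

Consider the walk that moves to each neighbor with probability $1/(2R)$ and otherwise stays. It is symmetric and lazy, and has conductance at least $\phi/(2R)$. By Cheeger's inequality, after $\tau=O(R^2\phi^{-2}\log n)$ steps it is within $n^{-c}$ of the uniform distribution in total variation, for any desired constant $c$. In particular $X$ has diameter at most $\tau$. In $O(\tau)$ rounds we elect a leader, compute $|X|$, and number the vertices consecutively along a BFS tree.

\subsection{Routing}

A \emph{routing task of load $K$} is a set of items of $O(1)$ words, each with a source vertex and the number of a destination vertex. Each vertex is the source of at most $K$ items and the destination of at most $K$ items.

\begin{lemma}
\label{lem:route}
A routing task of load $Q$ can be completed with high probability in $\tau\cdot2^{O(\log n/\log Q)}$ wide rounds.
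\end{lemma}

\begin{proof}
Let $\lambda=\lceil\sqrt Q\rceil$. Define nested \emph{blocks} of vertex numbers. The only block of level $0$ contains all vertices. A block $Y$ of level $j$ is split as evenly as possible into $\min\{\lambda,|Y|\}$ intervals, which are blocks of level $j+1$. Each of them has at least $|Y|/(2\lambda)$ vertices. At level $L=O(\log n/\log Q)$ all blocks are single vertices. Every vertex can compute this hierarchy from $|X|$.

For tasks of load $K\ge Q$ we define a procedure $\Move_j$. Its guarantee is that \emph{each item ends at a uniformly random vertex of the level-$j$ block of its destination, independently of the other items}. Then $\Move_L$ completes the task.

In $\Move_0$, each item takes $\tau$ independent steps of the walk. By symmetry of the walk, the expected number of items at any vertex at any step is at most $K$. With high probability it is never more than $2K$. So $\Move_0$ takes $t_0(K)=O(\tau K/Q)$ rounds.

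The procedure $\Move_{j+1}$ has four steps.
\begin{enumerate}
\item Apply $\Move_j$ to the items.
\item Each vertex creates $3K$ numbered \emph{probes}, with itself as source and destination. Apply $\Move_j$ to the probes, using fresh randomness and recording their movements.
\item Run these movements backward, so that each vertex learns where each of its probes ended.
\item Each vertex gives each item it holds the first unused probe that ended in the level-$(j+1)$ block of the item's destination. Replay the movements of step 2, with the items taking the places of their probes.
\end{enumerate}

Assume the guarantee for $\Move_j$. Let $w$ be a vertex in a block $Y$ of level $j$, let $Y'\subseteq Y$ be a block of level $j+1$, and put $\mu=K|Y'|/|Y|$. Then $\mu\ge Q/(2\lambda)=\omega(\log n)$. After step 1, the number of items at $w$ with destination in $Y'$ is a sum of independent indicators with mean at most $\mu$. The number of probes of $w$ that end in $Y'$ is such a sum with mean $3\mu$. By Chernoff bounds, with high probability the first number is at most $2\mu$ and the second is at least $2\mu$. So every item gets a probe.

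Now condition on the positions of the items after step 1, and on the level-$(j+1)$ block in which each probe ended. This determines the assignment in step 4. The endpoints of the probes are still independent and uniform within their blocks, and distinct items use distinct probes. This is the guarantee for $\Move_{j+1}$.

To make the independence exact, analyze an idealized process. In it, the walks of $\Move_0$ end at exactly uniform vertices, and an item without a probe jumps to an independent uniform vertex of the right block. Since $L=O(\sqrt{\log n})$, the recursion involves only $\poly(n)$ walks and Chernoff bounds. The real process therefore agrees with the idealized one with high probability.

The running times satisfy $t_{j+1}(K)\le t_j(K)+3t_j(3K)$. Hence $t_j(K)=O(10^j\tau K/Q)$, and $t_L(Q)=O(10^L\tau)$.
\end{proof}

\subsection{Sorting and Combining}

\begin{proof}[Proof of Lemma~\ref{lem:wide}]
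Give each vertex $Q$ \emph{slots}, and number all slots consecutively. For each token, place in one slot a record containing its key, its value and the number of that slot. Fill the unused slots with dummy records. A step in which each slot sends and receives at most one record is a routing task of load $Q$.

Sort the records by key with Batcher's network~\cite{Bat68}, in $O(\log^2n)$ such steps. Records with equal keys now occupy consecutive slots. For $s=0,1,2,\dots$, let slot $i$ receive a copy of the current record of slot $i+2^s$, and combine its value into its own if the keys agree. After $O(\log n)$ steps, the first slot of each key holds the aggregate for that key. The same doubling in the other direction copies the aggregate to all records with that key. A last step returns each record to its original slot. Apply Lemma~\ref{lem:route} to each of the $O(\log^2n)$ steps.
\end{proof}

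\section{Implications in Graph Algorithms}
\label{sec:implications}

\subsection{Laplacian Systems and Flows}

We use the following form of the solver of~\cite{FGLPSY21}.

\begin{lemma}[Anagnostides et al.~\cite{ALHZG22}]
\label{lem:alhzg}
Suppose that $\rho$-congested part-wise aggregation on $G$ can be solved in $O(\rho^ct)$ rounds for every $\rho$, where $c$ is an absolute constant. Then a Laplacian system on $G$ can be solved to error $\eps$ in $n^{o(1)}\,t\log(1/\eps)$ rounds with high probability.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:laplacian}]
By Theorem~\ref{thm:main}, Lemma~\ref{lem:alhzg} applies with $c=1$ and $t=\SQ(G)\cdot2^{O(\sqrt{\log n})}$.
\end{proof}

De Vos~\cite{dV23} showed that minimum cost maximum flow with polynomially bounded integer data can be solved exactly in $\Ot(\sqrt n)$ times the number of rounds of a Laplacian solve. With Theorem~\ref{thm:laplacian}, this gives $n^{1/2+o(1)}\,\SQ(G)$ rounds on every network. We make no optimality claim for this bound.

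\subsection{Spanning Trees, Cuts and Shortest Paths}

In a round of the Minor-Aggregation model~\cite{ZGYHS22}, a set of edges is contracted, and each resulting vertex computes aggregates over its nodes and its incident edges. Such a round can be simulated by $\polylog n$ part-wise aggregations on disjoint connected parts and $\polylog n$ further \congest rounds~\cite{ZGYHS22}.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By Theorem~\ref{thm:main} with $\rho=1$, a Minor-Aggregation round costs $\T(\SQ(G))$ \congest rounds. Bor\r{u}vka's algorithm finds a minimum spanning tree in $O(\log n)$ Minor-Aggregation rounds. Exact minimum cut takes $\polylog n$ such rounds with high probability~\cite{GZ22}. Undirected $(1+\eps)$-approximate single-source shortest paths take $\poly(1/\eps,\log n)$ such rounds~\cite{RGHZL22}. Polylogarithmic factors are absorbed by both expressions in the definition of $\T$.
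\end{proof}

\end{document}
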